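\documentclass[12pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\newtheorem*{question}{Question}
\newtheorem*{theononumber}{Theorem}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\len}{len}

\begin{document}
\title{Note on the order of the distortion of $(2,q)$-torus knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\pagestyle{plain}
\begin{abstract}
We prove that the distortion of the $(2,q)$-torus knot lies between two positive constant multiples of $q/\log q$. The same holds for the $(p,q)$-torus knot for every fixed $p\geq 2$.
\end{abstract}
\maketitle

\section{Introduction}
Gromov's distortion compares the two natural metrics on a rectifiable simple closed curve $\gamma\subset\R^3$. Writing $d_\gamma$ for the distance measured along the curve, one sets
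\begin{align*}
\delta(\gamma)=\sup_{v\neq w\in\gamma}\frac{d_\gamma(v,w)}{|v-w|},
\end{align*}
and the distortion of a knot type is the infimum over its rectifiable representatives. In 1983 Gromov~\cite{Gr} raised the problem whether this invariant is bounded. Pardon solved it with the following estimate for the torus knots $T_{p,q}$.

\begin{theononumber}[\cite{Pa}]
$\delta(T_{p,q})\geq \frac{1}{160}\min(p,q)$.
\end{theononumber}

Other families with unbounded distortion were found by Gromov and Guth~\cite{GG}, by Blair, Campisi, Taylor and Tomova~\cite{BCTT} and by Vasudevan~\cite{Va}. None of these results gives a growing bound for $T_{2,q}$. The arguments of \cite{Pa,GG,Va} use the distortion only to control the length of the curve in a ball divided by the radius, and $T_{2,q}$ has embeddings for which this ratio is bounded independently of $q$. Pardon expected that $\delta(T_{2,q})\to\infty$, which is still listed as open in~\cite{Va}. The best earlier lower bound we know of is the constant $5\pi/3$, proved by Denne and Sullivan~\cite{DS} for all nontrivial tame knots. In the other direction, Studer showed that the growth is slower than linear.

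\begin{theononumber}[\cite{St}]
$\delta(T_{2,q})\leq 7q/\log q$ for all odd $q\geq 50$.
\end{theononumber}

Studer also announced, without proof, that $7$ can be replaced by $\pi/2+o(1)$, and that this is optimal among embeddings which project linearly to the standard diagram. He asked whether $q/\log q$ is the true order of $\delta(T_{2,q})$ and, if so, whether the constant is $\pi/2$. We answer the first question affirmatively. No assumption is made on the embedding beyond rectifiability.

\begin{thm}\label{T1}
There is an absolute constant $c>0$ such that for all coprime integers $2\leq p<q$
\begin{align*}
\delta(T_{p,q})\geq \frac{c}{p}\cdot\frac{q}{\log q}.
\end{align*}
\end{thm}

We also extend the upper bound to any number of strands. The case $p=2$ is the estimate announced in~\cite{St}.

\begin{thm}\label{T2}
Fix $p\geq 2$. As $q\to\infty$ through the integers coprime to $p$,
\begin{align*}
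\delta(T_{p,q})\leq \Big(\pi\,\frac{p-1}{p}+o(1)\Big)\frac{q}{\log q}.
\end{align*}
\end{thm}

\begin{cor}
For every fixed $p\geq2$, and in particular for $p=2$, the distortion of $T_{p,q}$ is of order exactly $q/\log q$. Moreover, only finitely many torus knots have distortion below a given bound.
\end{cor}

For the last statement, multiply Theorem~\ref{T1} by Pardon's inequality to get $\delta(T_{p,q})^2\geq cq/(160\log q)$. Our constant $c$ is small, and we do not settle Studer's second question.

\section{Acknowledgments}
Several ideas are borrowed. Cutting boxes along planes chosen by integral geometry, and following the torus that carries the knot into smaller and smaller boxes, is the method of Pardon~\cite{Pa}. Step~2 below is a variant of his straightening lemma. Step~3 uses the normalization moves of Kneser and Haken. Lemma~\ref{L1} is a simple case of the theory of one-sided surfaces of Bredon and Wood~\cite{BW}, and such surfaces were used by Jaco, Rubinstein and Tillmann~\cite{JRT} to bound the size of triangulations from below. The use of logarithmic spirals for Theorem~\ref{T2} is due to Studer~\cite{St}.

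\section{Proof}
A spiral embedding of distortion $D$ makes about $D$ turns at each of about $\log D$ dyadic scales. For Theorem~\ref{T1} we have to show that no embedding does essentially better. The knot lies on the boundary of a solid torus $V$ and runs $q$ times along it. We cut space into cells, none of which contains a loop running along $V$. The distortion bound allows us to do this with about $D\log D$ faces, which meet the knot in about $D\log D$ points. Parts of these faces form a surface in $V$ with few crosscaps and few points on the knot, and this forces $q/p$ to be small.

\subsection{Two lemmas}
Let $K_0$ be the standard $(p,q)$-torus knot on a torus of revolution $T_0\subset S^3=\R^3\cup\{\infty\}$, and let $(S^3,T,K)$ be any smooth triple diffeomorphic to $(S^3,T_0,K_0)$. The torus $T$ bounds two solid tori $V$ and $V'$. We name them, and orient the meridian $\mu$ of $V$ and the meridian $\lambda$ of $V'$, so that
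$$[K]=q\lambda+p\mu\in H_1(T).$$

\begin{lem}\label{L1}
Let $S$ be a compact, piecewise smooth, properly embedded surface in $V$ that has odd intersection number with the core of $V$. Let $\omega$ be the largest number of disjoint one-sided simple closed curves in $S$. Then
$$q\leq \#(S\cap K)+2p\,\omega .$$
\end{lem}

\begin{proof}
Write $V=S^1\times D^2$, let $t$ be the radial coordinate and let $\Theta_t$ be the torus of radius $t$. After an isotopy, $S$ is smooth and meets a thin tube about the core in an odd number of meridian discs. We may also assume that on the rest of $S$ the function $t$ is Morse, with distinct critical values and no critical points on the boundary.

For a regular value $t$ the curve system $S\cap \Theta_t$ is homologous to $\mu$ modulo~$2$. It therefore has noncontractible components, and they all have the same class $\pm(\xi\lambda+\eta\mu)$ with $\eta$ odd. Put $\sigma(t)=\xi/\eta$. For small $t$ we have $\sigma(t)=0$.

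The slope $\sigma$ can change only at a saddle. The component of the level set through a saddle consists of two loops $c_1,c_2$, and its regular neighbourhood in $\Theta_t$ is a pair of pants or a torus with one hole. In the first case the level curves just below the saddle can be made disjoint from those just above it, so $\sigma$ does not change.

In the second case $c_1$ and $c_2$ cross at the saddle. The two resolutions have classes $c_1+c_2$ and $c_1-c_2$, whose intersection number is $\pm2$. So $\sigma$ changes by $2/|\eta\eta'|\leq2$, where $\eta,\eta'$ are the two denominators. Moreover $c_1$ is one-sided in $S$. Indeed, the gradient of $t|_S$ selects a side of $c_1$ at every point except the saddle, and this side switches when $c_1$ passes straight through the saddle.

Loops on different levels are disjoint, so $|\sigma(1)|\leq 2\omega$. A noncontractible component of $\partial S$ meets $K$ in at least
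$$|q\eta-p\xi|\geq q-p|\sigma(1)|\geq q-2p\,\omega$$
points.
\end{proof}

By an \emph{open ball} we mean an open euclidean ball or the complement in $S^3$ of a closed one. An open ball $U$ is \emph{essential} if the map $H_1(U\cap V)\to H_1(V)$ is nonzero.

\begin{lem}\label{L2}
Let $U$ be an essential open ball.
\begin{enumerate}
\item[(a)] There are two points of $K\cap U$ that divide $K$ into two arcs, each of which meets every essential open ball disjoint from $U$.
\item[(b)] Some loop in $U\setminus K$ is not freely homotopic in $S^3\setminus K$ to a power of a meridian of $K$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Since $H_1(U)=0$, the Mayer--Vietoris map
$$H_1(U\cap T)\to H_1(U\cap V)\oplus H_1(U\cap V')$$
is onto. Hence some class in $H_1(U\cap T)$ is nonzero in $V$ and zero in $V'$. Its image in $H_1(T)$ is a nonzero multiple of $\lambda$. Represent it by disjoint simple closed curves in $U\cap T$. The noncontractible ones are parallel in $T$, so one of them, say $\ell$, has class $\pm\lambda$.

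Consider the infinite cyclic cover of $T$ in which $\ell$ lifts to closed curves $\ell_i$, $i\in\Z$, numbered consecutively. Traverse $K$ once, starting at a point $a\in K\cap\ell$. With a suitable orientation this path lifts to a path from $\ell_0$ to $\ell_p$. As $p\geq2$, an interior point of the lift lies on $\ell_1$. Let $b\in K\cap \ell$ be its image.

An essential open ball disjoint from $U$ contains a simple closed curve $\ell'\subset T\setminus\ell$ of class $\pm\lambda$. One lift of $\ell'$ separates $\ell_0$ from $\ell_1$, and another one separates $\ell_1$ from $\ell_p$. So both arcs between $a$ and $b$ meet $\ell'$.

(b) The knot group is $\langle x,y\mid x^p=y^q\rangle$, where $y$ is the core of $V$. Some loop in $U\cap\operatorname{int}V$ is conjugate to $y^i$ with $i\neq0$. Its linking number with $K$ is $\pm pi$, so it is nontrivial. It has finite order in the quotient $\Z/p*\Z/q$. The meridian is $x^uy^v$ with $uq+vp=1$, and has infinite order in this quotient. So the loop is not conjugate to a power of the meridian.
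\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{T1}]
Let $\gamma$ be a rectifiable representative of $T_{p,q}$ with $D=\delta(\gamma)<\infty$. Thus $D\geq1$, and $\gamma=h(K_0)$ for a homeomorphism $h$ of $S^3$ fixing $\infty$. The letter $C$ denotes absolute constants, not always the same. We will show that
\begin{equation}\label{goal}
q\leq Cp\,D\log(2D).
\end{equation}
This implies the theorem, since either $D>q$ or $\log(2D)\leq2\log q$.

After a similarity, $\gamma$ lies in the open ball $B_0$ of radius $\rho=10^{-5}/D$ about the centre of the unit cube $Q_0$. For every closed set $Y$ the definition of distortion gives
\begin{equation}\label{length}
\len(\gamma\cap Y)\leq 2D\diam Y .
\end{equation}
Choose $\epsilon>0$ such that every loop in $S^3\setminus K_0$ of spherical diameter less than $\epsilon$ is freely homotopic to a power of a meridian. Put $s_j=2^{-j}$. Fix $N$ so large that $h^{-1}$ maps every ball of radius $s_N$ centred in $Q_0$ to a set of spherical diameter less than $\epsilon/2$. Our estimates will not depend on $N$.

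\medskip\noindent
\textit{Step 1: Boxes.}
We define partitions $\cP_0,\dots,\cP_N$ of $Q_0$ into closed rectangular boxes, starting with $\cP_0=\{Q_0\}$. To pass from $\cP_j$ to $\cP_{j+1}$, we repeat the following as long as some box has an edge longer than $s_{j+1}$: cut this box in two by a rectangle that is orthogonal to the edge and passes through its middle third. These rectangles are called \emph{walls}.

The members of $\cP_j$ are the boxes \emph{of level $j$}, and a box is always considered together with its level. Their edge lengths lie in $(s_j/3,s_j]$. In particular each of them is divided into at most $216$ boxes of level $j+1$.

The number of points of $\gamma$ on a wall, integrated over the possible positions of the wall, is at most the length of $\gamma$ in the box. The positions fill an interval of length at least $s_j/6$. So each wall $W$ used to divide $Q\in\cP_j$ can be chosen with
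\begin{equation}\label{wall}
\#(\gamma\cap W)\leq 6\len(\gamma\cap Q)/s_j\leq CD,
\end{equation}
where the second inequality is~\eqref{length}. Such positions have positive measure. We may therefore also require that no two walls are coplanar, and that each wall avoids the finitely many points of $\gamma$ on earlier walls. Then every point of $\gamma$ lies on at most one wall, and never on the boundary of a wall.

A \emph{face} of level $j$ is a two-dimensional intersection of two boxes of level $j$. It is a rectangle contained in a wall. The corners of these faces are the \emph{vertices} of level $j$, and $\Gamma_j$ denotes the union of their boundaries. We have $\Gamma_j\subset\Gamma_{j+1}$. By comparing volumes, a box has at most $C$ faces of its own level, and a face contains at most $C$ vertices of its own level.

Let $x$ be an interior point of $Q_0$. The walls of $\cP_j$ through $x$ are mutually orthogonal, and each of them has split one box containing $x$ in two. If there is one such wall, $x$ is an interior point of a face and $x\notin\Gamma_j$. If there are two, three boxes meet along a line, which is all of $\Gamma_j$ near $x$. If there are three, $x$ is a vertex, and four boxes divide a small sphere about $x$ in the pattern of the faces of a tetrahedron. In all cases the following holds.
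\begin{itemize}
\item[$(*)$] If the boxes of $\cP_j$ are coloured black and white, then near $x$ the intersection of the black and the white part is empty or a surface.
\end{itemize}

\medskip\noindent
\textit{Step 2: Smoothing the knot.}
We claim that there are diffeomorphisms $g$ of $S^3$, arbitrarily close to $h$, such that $K=g(K_0)$ is transverse to the walls, misses their boundaries, and satisfies
\begin{equation}\label{smooth}
\#(K\cap W)\leq\#(\gamma\cap W)\quad\text{for every wall }W.
\end{equation}
We use two classical results. Every homeomorphism of $S^3$ is a uniform limit of diffeomorphisms~\cite{Mo,Mu}. If disjoint simple closed curves in the boundary of an orientable $3$-manifold bound a singular planar surface, then a nonempty subcollection of them bounds an embedded planar surface~\cite{SW}.

About each point $x$ where $\gamma$ meets a wall, take a small closed ball $B_x$ which meets the union of the walls in a flat disc $\Delta_x$. We take these balls disjoint. Choose a small open ball $A_x$ about $h^{-1}(x)$ which meets $K_0$ in an unknotted arc and satisfies $h(\overline{A_x})\subset\operatorname{int}B_x$. Then choose a closed round disc $\Delta_x'\subset\Delta_x\cap h(A_x)$ centred at $x$.

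Let $g$ be a diffeomorphism close to $h$, with $K=g(K_0)$ transverse to the spheres $\partial B_x$. If $g$ is close enough, then $\Delta'_x\subset g(A_x)\subset \operatorname{int}B_x$, and $K$ meets the walls only in the interiors of the discs $\Delta'_x$. Also, $\partial\Delta_x$ has the same linking number with $K$ as with $\gamma$. This number is $0$ or $\pm1$, because $\gamma$ meets $\Delta_x$ only once.

The group $\pi_1(g(A_x)\setminus K)$ is generated by a meridian. Hence $\partial \Delta'_x$, and with it $\partial\Delta_x$, is homotopic in $B_x\setminus K$ to a point or to a meridian. Apply~\cite{SW} to $B_x$ minus a thin tube about $K$. A meridian alone bounds no disc there. So $\partial\Delta_x$ bounds a properly embedded smooth disc in $B_x$ which meets $K$ transversally in at most one point, and we can make it agree with $\Delta_x$ near its boundary. By Alexander's theorem, some diffeomorphism supported in $B_x$ takes this disc to $\Delta_x$. Composing $g$ with these diffeomorphisms proves the claim, as the balls $B_x$ are arbitrarily small.

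We fix $g$ so close to $h$ that $K\subset B_0$, that $hg^{-1}\colon K\to\gamma$ moves points by less than $s_N/10$, and that $g^{-1}$ maps balls of radius $s_N$ centred in $Q_0$ to sets of spherical diameter less than $\epsilon$.

\medskip\noindent
\textit{Step 3: One torus for all levels.}
Consider the smooth tori $T$ with $K\subset T\subset B_0$ such that $(S^3,T,K)$ is diffeomorphic to $(S^3,T_0,K_0)$, and such that $T$ misses all vertices and is transverse to all faces and their sides. They exist, since $g(T_0)$ can be pushed into $B_0$ and perturbed while $K$ stays fixed. Among them choose $T$ for which
$$\big(\#(T\cap\Gamma_1),\dots,\#(T\cap\Gamma_N)\big)$$
is least in the lexicographic order. We claim the following.
\begin{itemize}
\item[$(**)$] Let $f$ be a face of level $j$. Each of the two closed discs into which an arc of $T\cap f$ divides $f$ contains a point of $K$ or a vertex of level $j$.
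\end{itemize}

Suppose that such a disc $E$ contains neither. Passing to an outermost arc, we may assume that $E$ contains no other arc. The set $E\cap\partial f$ is a straight segment with its ends on $T$, so $E\subset B_0$ by convexity.

If $E$ contains closed curves of $T\cap f$, let $E'\subset E$ be the disc bounded by an innermost one. A noncontractible simple closed curve on $T$ that misses $K$ is parallel to $K$, and hence knotted. So $\partial E'$ bounds a disc $E''\subset T\setminus K$. Replace $E''$ by a copy of $E'$ pushed slightly off $f$. The sphere $E'\cup E''$ bounds a ball in $S^3$ which misses the rest of $T$, so this is the result of an isotopy of $S^3$ fixing $K$. It removes components of $T\cap f$, creates none, and adds no point to $T\cap\Gamma_j$.

We repeat this until either the arc has disappeared together with its two ends, or $E$ meets $T$ only in the arc. In the second case we push $T$ across $E$. As $\Gamma_j$ is a single straight segment near $E$, this removes the two ends of the arc from $T\cap\Gamma_j$ and adds nothing. In both cases the new torus lies in $B_0$, and $T\cap\Gamma_j$ has been replaced by a proper subset. Since $\Gamma_i\subset\Gamma_j$ for $i\leq j$, a small perturbation of the new torus contradicts minimality. This proves $(**)$.

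From now on $V$ and the word essential refer to this torus.

\medskip\noindent
\textit{Step 4: There are few essential boxes.}
For a box $Q$ of level $j$, let $B_Q\supset Q$ be the open ball of radius $s_j$ about its centre. Call $Q$ essential if $B_Q$ is. By Lemma~\ref{L2}(b) and the choice of $N$ and $g$, no box of level $N$ is essential. On the other hand, if $s_j\geq10\rho$, then a box $Q\in\cP_j$ containing the centre of $Q_0$ is essential, because $B_Q\supset B_0\supset T$. Let $n$ be the last level which has an essential box, and let $Q_*$ be such a box. Then $n<N$ and $s_n<20\rho$.

Apply Lemma~\ref{L2}(a) to $B_{Q_*}$, and transport the two points and the two arcs to $\gamma$ by $hg^{-1}$. We obtain points $a,b\in\gamma$ with $|a-b|\leq3s_n$, and closed arcs $\alpha,\beta$ between them. We let $\alpha$ be the shorter one, so that
\begin{equation}\label{short}
\len\alpha\leq3Ds_n .
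\end{equation}

Let $Q$ be an essential box of level $j\leq n$, with centre $z$. Then there are points $v\in\alpha$ and $w\in\beta$ within distance $4s_j$ of $z$. Indeed, if $B_Q$ meets $B_{Q_*}$ we take $v=w=a$, and otherwise we use Lemma~\ref{L2}(a). Every path in $\gamma$ from $v$ to $w$ contains $a$ or $b$, so $d_\gamma(v,\{a,b\})\leq 8Ds_j$. Every point of $\gamma\cap Q$ is within distance $5s_j$ of $v$. Hence $v$ and $\gamma\cap Q$ are contained in
$$G_j=\{u\in\gamma : d_\gamma(u,\{a,b\})\leq13Ds_j\}.$$
This set does not depend on $Q$. It has at most two components and length at most $52Ds_j$. All essential boxes of level $j$ lie in its $5s_j$-neighbourhood, which has volume at most $CDs_j^3$. Together with \eqref{wall} and~\eqref{smooth} this gives:
\begin{itemize}
\item[$(\dagger)$] At each level there are at most $CD$ essential boxes. The walls that divide them into boxes of the next level contain at most $CD$ points of $K$ in total.
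\end{itemize}

Next we discard the large scales. Put $R=6Ds_n<1/500$, and let $\overline B$ be the closed ball of radius $R$ about $a$. It contains $B_{Q_*}$, and by~\eqref{short} it contains the arc of $K$ corresponding to $\alpha$. By Lemma~\ref{L2}(a), the open ball $S^3\setminus\overline B$ is not essential. Let $m$ be the level with $R\leq s_m<2R$. Then
\begin{equation}\label{levels}
0\leq n-m\leq\log_2(12D).
\end{equation}

\medskip\noindent
\textit{Step 5: Cells.}
Call a box of level $m$ \emph{inner} if it meets $\overline B$, and \emph{outer} otherwise. There are at most $C$ inner boxes, and they lie in the interior of $Q_0$. Starting with the inner boxes, replace every essential box by the boxes of the next level that it contains, and repeat. The process stops at level $n+1$ at the latest. We call the resulting boxes \emph{cells}. As one further cell we take the union of the outer boxes with $S^3\setminus\operatorname{int}Q_0$, which lies in $S^3\setminus\overline B$. The cells cover $S^3$, have disjoint interiors, and each is contained in an open ball that is not essential.

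We tile the common boundaries of the cells by faces. Let $Q$ be a cell of level $j$, and let $Q'$ be an outer box or another cell of level at most $j$. Since $Q'$ is a union of boxes of level $j$, a two-dimensional intersection $Q\cap Q'$ is a union of level $j$ faces of $Q$. Let $\cF$ be the set of all faces obtained in this way. An interior point of one of them lies on no other. Put
$$F=\#\cF,\qquad P=\sum_{f\in\cF}\#(K\cap f).$$

Each cell $Q$ contributes at most $C$ faces. Each face lies either on the boundary of an inner box, or in a wall dividing an essential box whose level is between $m$ and $n$. The boundary of an inner box is covered by six walls, to which \eqref{wall} and~\eqref{smooth} apply. So $(\dagger)$ and~\eqref{levels} yield
\begin{equation}\label{count}
F+P\leq CD\log(2D).
\end{equation}

\medskip\noindent
\textit{Step 6: A surface with few crosscaps.}
The connected double cover of $V$ has a section over $U\cap V$ for every open ball $U$ that is not essential. For each cell, choose such a ball containing it and such a section. Let $S$ be the set of points of $V$ that lie in two cells whose sections differ at that point.

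Near a point of $V$, the two sheets of the cover colour the cells black and white. By $(*)$ and the transversality of $T$, the set $S$ is a compact, properly embedded surface in $V$. It is a union of \emph{pieces}, by which we mean components of $f\cap V$ with $f\in\cF$. The sections fit together over $V\setminus S$, and they change sheets across $S$. Since the core of $V$ has no closed lift, its intersection number with $S$ is odd. We replace $S$ by a component with the same property. Clearly $\#(S\cap K)\leq P$.

It remains to bound the number $\omega$ of Lemma~\ref{L1}. If some piece of $S$ misses the boundary of its face, then it is all of $S$, and $\omega=0$. Assume that this does not happen.

The arcs of $T\cap f$ cut a face $f\in\cF$ into closed discs $E$. Let $e(E)$ be the number of these arcs on the boundary of $E$. The discs are the nodes of a tree whose edges are the arcs, and $e(E)$ is the degree of $E$. In a finite tree, the sum of $\max(e-2,0)$ over the nodes is at most the number of leaves. By $(**)$ every leaf contains a point of $K$ or one of at most $C$ vertices, and a point lies in at most two discs. Therefore
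\begin{equation}\label{tree}
\sum_{E\subset f}\max\big(e(E)-2,0\big)\leq2\,\#(K\cap f)+C .
\end{equation}

Every piece of $S$ is one of the discs $E$ with some holes, bounded by closed curves of $T\cap f$, and different pieces belong to different discs. Filling in the holes abstractly, we get a connected surface $\widehat S\supset S$ made of discs $E$. They are glued along the sets $E\cap\partial f$, which have Euler characteristic $e(E)$. Let $\Lambda$ be the union of these sets, and let $\nu(x)$ be the number of discs of $\widehat S$ containing $x\in\Lambda$.

If $x$ is not a corner of a face in $\cF$, then the faces through $x$ are locally half-planes, and $\nu(x)=2$ because $S$ is a surface. At each of the at most $4F$ corners we have $\nu(x)\leq12$, since every face through $x$ occupies at least one of the twelve coordinate quadrants at $x$. Summing over the discs of $\widehat S$ and over the corners in $\Lambda$, we have
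\begin{align*}
\chi(\widehat S)&=\chi(\Lambda)+\sum_E\big(1-e(E)\big),\\
\sum_E e(E)&=2\chi(\Lambda)+\sum_x\big(\nu(x)-2\big).
\end{align*}
With~\eqref{tree} it follows that
$$-2\chi(\widehat S)=\sum_E\big(e(E)-2\big)+\sum_x\big(\nu(x)-2\big)\leq2P+CF .$$
A connected compact surface with $\omega$ disjoint one-sided curves has Euler characteristic at most $2-\omega$. Hence $\omega\leq 2+P+CF$, and Lemma~\ref{L1} gives
$$q\leq P+2p\,(2+P+CF).$$
By~\eqref{count} this proves~\eqref{goal}.
\end{proof}

\subsection{The upper bound}
A full twist on $p$ strands can be made by letting $p-1$ of the strands turn, one at a time, around the previous ones. We place these turns on logarithmic spirals, half of them on either side of a base point of the knot.

\begin{proof}[Proof of Theorem~\ref{T2}]
Fix $0<\epsilon<1/2$ and write $q=np+q_0$ with $0<q_0<p$. We may assume that $q_0$ is fixed. The symbols $O$ and $o$ refer to $q\to\infty$, with constants depending on $p$ and $\epsilon$. Put
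$$m=\lfloor p/2\rfloor,\qquad k=(1-\epsilon)\,\frac{p}{\pi(p-1)}\cdot\frac{\log q}{q}.$$
For $1\leq i\leq m$ let $n_i=n$ if $i<p/2$, and $n_i=\lceil n/2\rceil$ if $i=p/2$. Define radii by
$$R_0=k,\qquad r_i=R_{i-1}\log q,\qquad R_i=r_i\,e^{2\pi kn_i}.$$
Since $\sum n_i=(p-1)q/(2p)+O(1)$, we have
$$R_m=(1+o(1))\,k\,q^{1-\epsilon}(\log q)^m\longrightarrow0 .$$
The spiral $s\mapsto r_ie^{ks}(\cos s,\pm\sin s)$ passes from radius $r_i$ to radius $R_i$ in $n_i$ turns. The length of any arc of it is $\sqrt{1+k^2}/k$ times the difference of the radii of its ends.

We build a braid in the cylinder $x^2+y^2\leq1$, $0\leq z\leq4m$. Its strands are oriented upwards and labelled by the integers $j$ with $-p/2<j\leq p/2$. The heights $4i-3$ and $4i-1$ are the first and second \emph{station of index $i$}. At each station one \emph{moving} strand turns around some \emph{inner} strands, as follows.
\begin{itemize}
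\item Let $i<p/2$. At the first station strand $-i$ makes $n$ turns inwards around the strands $-i<j\leq i$. At the second station strand $i$ makes $n$ turns outwards around the strands $|j|<i$.
\item Let $i=p/2$. Strand $i$ makes $\lceil n/2\rceil$ turns outwards at the first station and $\lfloor n/2\rfloor$ turns inwards at the second, both times around the strands $|j|<i$.
\end{itemize}

The turns are made in the positive sense, along a horizontal spiral as above with centre on the $z$-axis and inner radius $r_i$. Both ends of the spiral lie in the $(x,z)$ plane, where $x$ has the sign of the label of the moving strand. Everything else lies in the $(x,z)$ plane. An inner strand $j$ passes the station at $x=\epsilon r_ij/p$. A strand $j$ that is neither inner nor moving passes it at $x=\epsilon j/p$. At even heights every strand $j$ is at $x=\epsilon j/p$, and between integer heights the strands are straight. For large $q$ these segments are disjoint and satisfy $|dx/dz|\leq\epsilon$, and each spiral surrounds exactly its inner strands.

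Let $\tau_I$ denote the full twist on a set $I$ of consecutive strands. One turn of a neighbouring strand $j$ around $I$ is the braid $\tau_{I\cup\{j\}}\tau_I^{-1}$. The sets that occur are $\{0\}\subset\{0,1\}\subset\{-1,0,1\}\subset\cdots$. Their twists commute, and the product telescopes to $n$ full twists on all $p$ strands.

Some conjugate of the braid $(\sigma_1\cdots\sigma_{p-1})^{q_0}$ induces the permutation $j\mapsto j+1$ modulo $p$, because all $p$-cycles are conjugate. We append this conjugate and close up, using polygonal arcs that do not depend on $q$ and meet the cylinder only in their ends. The full twist is central and equals $(\sigma_1\cdots\sigma_{p-1})^p$, so the resulting curve $\gamma$ represents $T_{p,q}$. Its length is $O(R_m/k)=o(1/k)$.

Fix a base point on strand $0$. Going forwards from it we meet the outward spirals in the order of their indices, and going backwards we meet the inward spirals in that order. Each is entered at its inner end. At a station of index $i$, the inner end of the spiral and the points of the inner strands are thus reached through spirals of smaller index only. (For the inner strand $i$ at a first station, note that its own spiral comes later.) So the mutual distances of these points along $\gamma$ are
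\begin{equation}\label{inner}
O(R_{i-1}/k)=o(r_i/k).
\end{equation}

The \emph{zone} of a station is the part of its moving and inner strands within height $1/2$ of it. We bound $d_\gamma(v,w)/|v-w|$ in three cases.

\medskip\noindent
\textit{Case 1: No zone contains both $v$ and $w$.}
As $q\to\infty$ the spirals shrink to their centres, and $\gamma$ converges to a closed polygon whose only multiple points are these centres. Hence either $|v-w|$ is bounded below by a positive constant, or $v$ and $w$ lie on one segment, or they lie on two adjacent segments whose angle is bounded away from zero. The ratio is $o(1/k)$ in each situation.

\medskip
In the other two cases $v$ and $w$ lie in the zone of a station of index $i$. We move the centre of its spiral to the origin. Put $\bar v=v$ if $v$ has height $z(v)=0$. Otherwise let $\bar v$ be the end at height $0$ of the segment containing $v$. Define $\bar w$ in the same way.

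\medskip\noindent
\textit{Case 2: $v$ and $w$ lie on the same strand.}
If they lie on one segment, the ratio is $1$. If not, then $|z(v)|+|z(w)|\leq|v-w|$. Comparing distances from the $z$-axis gives $\big||\bar v|-|\bar w|\big|\leq(1+\epsilon)|v-w|$. Therefore
$$d_\gamma(v,w)\leq2|v-w|+\frac{\sqrt{1+k^2}}{k}\,\big||\bar v|-|\bar w|\big|\leq\frac{1+\epsilon+o(1)}{k}\,|v-w| .$$

\medskip\noindent
\textit{Case 3: $v$ and $w$ lie on different strands.}
We may assume that $v$ lies on an inner strand. Let $v'$ be the point of this strand at the height of $w$. The horizontal gap between the two strands grows as we move away from the station, so
$$|\bar v-\bar w|\leq|v'-w|\leq(1+\epsilon)|v-w| .$$
If $w$ also lies on an inner strand, then $|\bar v-\bar w|\geq\epsilon r_i/p$, and the ratio is $o(1/k)$ by~\eqref{inner}. If $w$ lies on the moving strand, then $|\bar w|\geq r_i$, and hence $|\bar v-\bar w|\geq(1-\epsilon)|\bar w|$. By~\eqref{inner} we get
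$$d_\gamma(v,w)\leq\frac{1+o(1)}{k}\,|\bar w|\leq\Big(\frac{1+\epsilon}{1-\epsilon}+o(1)\Big)\frac{|v-w|}{k}.$$

\medskip
The three cases give
$$\delta(\gamma)\leq\Big(\frac{1+\epsilon}{(1-\epsilon)^2}+o(1)\Big)\,\pi\,\frac{p-1}{p}\cdot\frac{q}{\log q},$$
and $\epsilon$ was arbitrary.
\end{proof}

The proof of Theorem~\ref{T1} loses a large constant factor in the subdivision into boxes. It also loses a factor of order $p$, because in Lemma~\ref{L1} one crosscap can replace $2p$ points of the knot. What remains is the following, which for $p=2$ is the second half of Studer's question.

\begin{question}
Is Theorem~\ref{T2} asymptotically sharp? That is, does $\delta(T_{p,q})\cdot(\log q)/q$ tend to $\pi(p-1)/p$ for every fixed $p\geq2$?
\end{question}

\end{document}
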